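\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[centering,vscale=0.75,hscale=0.72]{geometry}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{example}[thm]{Example}
\newtheorem{question}[thm]{Question}
\newtheorem{construction}[thm]{Construction}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cE}{\mathcal E}
\newcommand{\cN}{\mathcal N}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\tS}{\widetilde S}
\newcommand{\sEnd}{\mathcal End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ext}{Ext}
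\DeclareMathOperator{\Spec}{Spec}

\begin{document}
\title[Holomorphic cylinders and Lie algebras]{Counts of holomorphic cylinders\\ in log Calabi-Yau surfaces\\ are weight multiplicities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A positive Looijenga pair determines a simply laced semisimple Lie algebra. We prove that Yu's counts of holomorphic cylinders with a given spine are the weight multiplicities of a finite-dimensional representation of this Lie algebra. Gluing of spines corresponds to the tensor product. More precisely, the representation is a direct sum of tensor products of universal modules, one module for each vertex of the Dynkin diagram. The summands are indexed by the cylinders on the most degenerate surface in the deformation class. This strengthens Yu's positivity, integrality and gluing theorems. The proof uses the Nash problem for surfaces, Hecke correspondences and vanishing cycles.
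\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The mirror of a log Calabi-Yau surface is built from counts of holomorphic curves with boundary on the fibers of an SYZ fibration. In \cite{Yu1}, Yu defined such counts for cylinders by means of non-archimedean geometry. In \cite{Yu2}, he proved that they are nonnegative integers and that they multiply when cylinders are glued.

His positivity theorem concerns one curve class at a time. In this paper we prove a stronger positivity, which ties the different curve classes together: the generating function of the counts is the character of a representation.

\medskip
Here are the statements. Let $(Y,D)$ be a Looijenga pair, so that $Y$ is a smooth complex projective surface and $D\in|-K_Y|$ is a singular nodal curve. As in \cite{Yu2}, we assume that the pair is \emph{positive}, which means that the intersection matrix of the components of $D$ is not negative semi-definite. For a spine $L$ and a class $\beta\in H_2(Y,\Z)$, let $N(L,\beta)$ be Yu's count of cylinders, and put
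\[N(L)=\sum_\beta N(L,\beta)\,z^\beta .\]

Let $D^\perp\subset H_2(Y,\Z)$ be the orthogonal complement of the components of $D$. It is negative definite by the Hodge index theorem. Hence
\[\Phi=\{\alpha\in D^\perp \mid \alpha^2=-2\}\]
is a simply laced root system. Let $\fg$ be the corresponding semisimple Lie algebra, with root vectors $e_\alpha$ and coroots $h_\alpha$. A \emph{graded $\fg$-module} is a finite-dimensional module $V=\bigoplus_{\beta\in H_2(Y,\Z)}V_\beta$ such that $h_\alpha$ acts on $V_\beta$ by the intersection number $\beta\cdot\alpha$, and $e_\alpha V_\beta\subset V_{\beta-\alpha}$.

\begin{thm}[Positivity in the representation ring]\label{thm:main}
For every positive Looijenga pair and every spine $L$, there is a graded $\fg$-module $V(L)$, unique up to isomorphism, such that
\[N(L,\beta)=\dim V(L)_\beta\qquad\text{for all }\beta.\]
If $L^3$ is obtained by gluing $L^1$ and $L^2$, then $V(L^3)\simeq V(L^1)\otimes V(L^2)$.
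\end{thm}

We deduce this from a more precise result. The pair $(Y,D)$ deforms to a pair $(Y_0,D)$ whose interior contains $(-2)$-curves $E_1,\dots,E_r$ forming a base of $\Phi$. We write $\alpha_i$ for $E_i$ viewed as a simple root, and $\varpi_i$ for the fundamental weights. On $Y_0$ the count $N(L,\beta)$ is virtual, because bubbles form along the $E_i$. Let $n(L,\gamma)\in\Z_{\ge0}$ be the actual number of cylinders of class $\gamma$ on $Y_0$ that have no bubbles (see Section~\ref{sec:review}). It vanishes unless $\gamma$ is \emph{dominant}, that is, $\gamma\cdot E_i\ge 0$ for all $i$.

\begin{thm}[Factorization formula]\label{thm:factor}
There are polynomials $\Theta_1,\dots,\Theta_r\in\Z_{\ge0}[z^{E_1},\dots,z^{E_r}]$ with constant term $1$, depending only on the Dynkin diagram, with the following properties.
\begin{enumerate}
\item For each $i$ there is a finite-dimensional $\fg$-module $W_i$ whose character is $e^{\varpi_i}\,\Theta_i|_{z^{E_j}=e^{-\alpha_j}}$.
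\item For every spine $L$,
\[N(L)=\sum_\gamma n(L,\gamma)\,z^\gamma\prod_{i=1}^r\Theta_i^{\,\gamma\cdot E_i}.\]
\item If $L^3$ is obtained by gluing $L^1$ and $L^2$, then
\[n(L^3,\gamma)=\sum_{\gamma^1+\gamma^2=\gamma}n(L^1,\gamma^1)\,n(L^2,\gamma^2).\]
\end{enumerate}
\end{thm}

Thus the inequalities $N(L,\beta)\ge 0$ of \cite{Yu2} belong to a much larger system.

\begin{cor}\label{cor:ineq}
Let $\beta$ be a dominant class.
\begin{enumerate}
\item The coefficient of $z^\beta$ in $N(L)\prod_{\alpha>0}(1-z^\alpha)$ is at least $n(L,\beta)$.
\item If $v\in\sum_i\Z_{\ge0}E_i$ and $\beta+v$ is dominant, then $N(L,\beta+v)\ge N(L,\beta)$.
\end{enumerate}
\end{cor}

\begin{example}
If $\varpi_i$ is minuscule, then $W_i$ is irreducible. In particular, in type $A$ the $W_i$ are the exterior powers of the standard module.

Now let $Y$ be a general del Pezzo surface of degree one and $D$ a nodal anticanonical curve, so that $\fg=\mathfrak e_8$. Take a short spine that crosses the ray of $D$ with incidence one and with the smallest nonzero bend. By \cite{HY}, its generating function is, up to a monomial, the sum over the $240$ lines and the $11$ other nodal anticanonical curves. So $V(L)=\mathfrak e_8\oplus\C^3$. On $Y_0$, the $240$ lines collapse onto a fiber of type $II^*$, and so do ten of the nodal curves. Accordingly $W_i=\mathfrak e_8\oplus\C^2$ for the adjoint vertex, and $V(L)=W_i\oplus\C$.
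\end{example}

The proof has two parts. In the first, we contract the curves $E_i$ to rational double points. A cylinder on $Y_0$ then passes through the singular points along arcs whose lifts are transverse to the $E_i$. When the singularity is smoothed, each arc deforms in finitely many ways, and $\Theta_i$ counts them. The main point is that this count is the same for all transverse arcs. This follows from the solution of the Nash problem.

In the second part, we realize the coefficients of $\Theta_i$ as numbers of rational curves on an auxiliary surface. We show that these curves are exactly the critical points of a function on a moduli space of one-dimensional sheaves. So their number is the dimension of a space of Lefschetz thimbles. That space survives on the degenerate surface, where Hecke correspondences along the $E_i$ make $\fg$ act on it.

Our theorems cover all the pairs treated in \cite{Yu2}. For pairs that are not positive one still has the wall functions of \cite{GHK}, and the following question is natural. We do not answer it, since our argument requires the $(-2)$-curves to be contractible.

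\begin{question}
For an arbitrary Looijenga pair, are the coefficients of the wall functions characters of integrable modules over the Kac--Moody algebra defined by the internal $(-2)$-curves of the pair with trivial period point?
\end{question}

\medskip
\noindent\textbf{Related works.}
Keel--Yu \cite{KY} and Keel--White--Yu \cite{KWY} extended the numerical positivity of non-archimedean counts to affine log Calabi-Yau varieties of any dimension. Hinault--Yu \cite{HY} identified the cylinder counts of affine surfaces with the coefficients of the logarithmic wall functions, so Theorem~\ref{thm:main} applies to those coefficients too.

The closest earlier results concern particular root systems. In type $A_1$, Theorem~\ref{thm:factor}(2) is the analogue of the formula of Abramovich--Bertram \cite{AB} and Vakil \cite{Va}. The polynomials $\Theta_i$ of type $A_n$ appear in the toric disk counts of Lau--Leung--Wu \cite{LLW}. For the type $A$ subsystems visible in a toric model, positivity of wall functions in the elementary symmetric functions follows from Burcroff--Lee--Mou \cite{BLM}. Bousseau \cite{Bo} proved a positivity of this kind for the cubic surface, of type $D_4$, from explicit wall functions. In physics, BPS states are expected to form representations of the flavor group, and Hollands--Neitzke \cite{HN} computed many examples for $E_6$.

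The action of $\fg$ by Hecke correspondences is an idea of Nakajima \cite{Na}, carried out for sheaves on surfaces by Yoshioka \cite{Yo}. We include a proof in the relative form that we need. Counting rational curves by compactified Jacobians goes back to Yau--Zaslow and Beauville \cite{Be}. Our study of critical points is related to \cite{FGS,MS}, and the finite-dimensional reduction of spaces of arcs is in the spirit of \cite{GK}.

\section{Review of the counting of cylinders}\label{sec:review}

In this section, we recall what we need from \cite{Yu1,Yu2} and define the numbers $n(L,\gamma)$.

Put $X=Y\setminus D$. A spine $L$ is a piecewise linear path in the base of the non-archimedean SYZ fibration of $X$, subject to the conditions of \cite[\S3]{Yu2}. Extending both ends of $L$ to infinity determines a toric blowup $(Y',D')$, two components $D_1,D_2$ of $D'$, two positive integers $m_1,m_2$, and a class $\delta$ which is a sum of components of $D$.

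A \emph{core} through a point $p\in X$ is a map $f\colon\PP^1\to Y'$ with $f(1)=p$ that meets $D'$ only at $0$ and $\infty$, in the interiors of $D_1$ and $D_2$, with orders $m_1$ and $m_2$. A \emph{decorated core} is a three-pointed stable map obtained from a core by attaching trees of rational curves that map into $X$. For $\beta\in H_2(Y,\Z)$, let $\widehat\beta$ be the class on $Y'$ that pushes forward to $\beta+\delta$ and has the same boundary intersection numbers as a core. If there is no such class, then $N(L,\beta)=0$. We use three facts.

\begin{enumerate}
\item[(Y1)] For $p$ in a Zariski dense set of points of $X$ over a non-archimedean field, there is a set $\mathcal C(L,p)$ of cores through $p$, namely those whose spine is the extension of $L$, with the following property. The decorated cores of class $\widehat\beta$ with core in $\mathcal C(L,p)$ form an open and closed substack of the proper stack of stable maps with the above incidence conditions. Its virtual degree is $N(L,\beta)$. See \cite[\S2, Proposition~4.12, Lemma~4.13]{Yu2}.
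\item[(Y2)] The number $N(L,\beta)$ is invariant under deformations of $(Y,D)$. See \cite[\S5]{Yu2}.
\item[(Y3)] If $L^3$ is obtained by gluing $L^1$ and $L^2$, then $N(L^3)=N(L^1)N(L^2)$. See \cite[Theorem~1.2]{Yu2}.
\end{enumerate}

The obstruction theory in (Y1), relative to the stack of curves, is given by the cohomology of $f^*T_{Y'}(-\log D')\otimes\cO(-[1])$. In \cite{Yu1} the maps are replaced by their graphs in a compactification of $\mathbb G_m\times X$. Near decorated cores this changes neither the moduli space nor the obstruction theory.

The \emph{period point} of a Looijenga pair is the restriction map $D^\perp\to\operatorname{Pic}^0(D)\simeq\C^*$. The period map is a local isomorphism on the versal deformation space, and every pair deforms to a pair $(Y_0,D)$ with trivial period point \cite{GHKmod}. In particular, the interior of a very general deformation contains no complete curve \cite[Proposition~5.4]{Yu2}. The next lemma is standard.

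\begin{lem}
The irreducible complete curves in $Y_0\setminus D$ are $(-2)$-curves $E_1,\dots,E_r$, and they form a base of $\Phi$.
\end{lem}
\begin{proof}
These curves have negative square and canonical degree zero, so they are $(-2)$-curves. They are effective and meet nonnegatively in a negative definite lattice, so they are linearly independent.

Let $\alpha\in\Phi$, and suppose that neither $\alpha$ nor $-\alpha$ is effective. Then $h^0(\alpha)=h^2(\alpha)=0$, and Riemann--Roch gives $h^1(\alpha)=0$. Since $\alpha|_D$ is trivial, $H^1(\cO_D)=\C$ injects into $H^2(\alpha+K)=H^0(-\alpha)^*=0$, which is absurd. So $\pm\alpha$ is effective. By positivity, there is an effective divisor with support $D$ that has positive degree on each component of $D$ \cite[Lemma~6.9]{GHK}. It has degree zero on $\alpha$, so $\pm\alpha$ is a sum of the $E_i$.
\end{proof}

Write $E=\bigcup E_i$ and $Q=\bigoplus\Z E_i$.

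\begin{lem}\label{lem:general}
On $Y_0$, for $p$ outside a proper Zariski closed subset, there are finitely many cores through $p$. For each of them, $f^*T_{Y_0'}(-\log D')$ is trivial and $f$ meets $E$ transversally at smooth points of $E$.
\end{lem}
\begin{proof}
An irreducible curve that meets $D'$ properly and nontrivially has square at least $-1$. As $D^\perp$ is negative definite, the cores lie in finitely many classes.

By generic smoothness, the degree zero bundle $f^*T(-\log D')$ is globally generated, hence trivial, for every core through a general point (see \cite[Proposition~5.1]{Yu2}). The cores with this property form a smooth surface $H$, and evaluation at any point of $\mathbb G_m$ is \'etale on $H$. So $H\times\mathbb G_m\to Y_0\setminus D$ is smooth. The preimage of the nodes of $E$ is a curve, which does not dominate $H$. The preimage of the smooth locus of $E$ is a smooth surface, which is \'etale over a dense open subset of $H$. The lemma follows.
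\end{proof}

For such a point $p$ as in (Y1), we let $n(L,\gamma)$ be the number of cores of class $\widehat\gamma$ in $\mathcal C(L,p)$. We will see in Section~\ref{sec:end} that it does not depend on $p$. Note that $\widehat\gamma\cdot E_i=\gamma\cdot E_i$.

\section{Arcs through a rational double point}\label{sec:arcs}

In this section, we construct the polynomials $\Theta_i$. We may assume that the Dynkin diagram is connected.

Let $S_b=\{\Psi(\,\cdot\,;b)=0\}\subset\C^3$, for $b$ in a Cartan subalgebra $\fh$, be the versal deformation of the rational double point $S_0$, pulled back to $\fh$. It has a simultaneous resolution $\tS_b\to S_b$, and $S_b$ is smooth when $b$ is regular. Every deformation of a neighborhood of $E\subset\tS_0$ is induced from this family \cite{Ar,BW}. The second homology of its total space is $Q$.

Let $\Delta$ be the closed unit disk with coordinate $w$. Let $R$ be the Banach algebra of continuous functions on $\Delta$ that are holomorphic in the interior. A \emph{transverse arc of type $i$} is a map $a\colon\Delta\to S_0$, holomorphic near $\Delta$, whose lift $\tilde a$ to $\tS_0$ meets $E$ only at $w=0$, transversally, at a smooth point of $E$ lying on $E_i$.

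We use the following theorem of Fern\'andez de Bobadilla and Pe Pereira \cite{FP}, which is the form in which they solve the Nash problem.
\begin{quote}
There is no holomorphic family of germs of arcs $a_s\colon(\C,0)\to(S_0,0)$ such that $a_0$ is transverse of type $i$, while $\tilde a_s(0)\in E_j$ for all $s\neq0$ and some $j\ne i$.
\end{quote}

\begin{lem}\label{lem:wedge}
Let $s\mapsto a_s\in R^3$ be a holomorphic family of maps $\Delta\to S_0$, with $a_0$ transverse of type $i$. For small $s$, it lifts to a holomorphic family of maps $\Delta\to\tS_0$.
\end{lem}
\begin{proof}
For small $s$, the meromorphic lift of $(w,s)\mapsto a_s(w)$ can be indeterminate only at $(0,0)$. Resolve it by point blowups. The fiber over $s=0$ then pushes forward to $\tilde a_0(\Delta)+v$, with $v\in Q$ effective. We must show that $v=0$.

For $s\ne0$, the disk $\tilde a_s$ meets $E_j$ with total multiplicity $\mu_j=\delta_{ij}+v\cdot E_j\ge0$. Suppose that $\mu_j>0$ for some $j\neq i$. After a base change in $s$ and a translation in $w$, we obtain a family excluded by the theorem above. Hence $\mu_j=0$ for $j\ne i$.

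If $v\neq0$, then $0>v^2=v_i(\mu_i-1)$, where $v_i$ is the coefficient of $E_i$ in $v$. So $\mu_i=0$ as well, and the disk $a_s$ avoids the singular point. Its boundary is homotopic to a meridian of $E_i$, which is therefore trivial in $\pi_1(S_0\setminus0)$. This is false: under the McKay correspondence, the meridians represent the nontrivial conjugacy classes of that group \cite{IR}.
\end{proof}

\begin{construction}\label{const:slice}
Let $a=(a_1,\dots,a_m)$ be transverse arcs of types $i_1,\dots,i_m$, possibly in different singularities. Let $(T,0)$ be a germ of complex manifold, with maps $b_l$ to the corresponding Cartan subalgebras such that $b_l(0)=0$. Call $t$ \emph{regular} if all $b_l(t)$ are regular, and assume that such $t$ exist.

The tuples of maps from $\Delta$ to the resolutions that are close to $(\tilde a_l)$ form a Banach manifold $P$. Composition with the contractions embeds $P$ in $R^{3m}$. A \emph{slice} is a holomorphic germ $\pi$ from $(R^{3m}\times T,(a,0))$ to a Banach space, with $\pi(a,0)=0$, whose restriction to $P\times0$ is a local isomorphism. We consider the equations
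\begin{equation}\label{eq:system}
\Psi_l(a'_l;b_l(t))=0\quad(1\le l\le m),\qquad \pi(a',t)=0,
\end{equation}
for $a'$ close to $a$. For regular $t$, the disks $a_l'$ lift to the simultaneous resolutions, and their boundaries are close to those of the $\tilde a_l$. So $\sum_l(\tilde a'_l-\tilde a_l)$ defines a class $v(a')\in Q$.
\end{construction}

\begin{prop}\label{prop:local}
There are polynomials $\Theta_i\in\Z_{\ge0}[Q]$, depending only on the Dynkin diagram and on $i$, with the following property. For small regular $t$, the system \eqref{eq:system} has finitely many solutions near $a$, and the sum of $z^{v(a')}$ over them, counted with multiplicities, is $\prod_l\Theta_{i_l}$.
\end{prop}
\begin{proof}
We first show that \eqref{eq:system} is Fredholm of index zero. Consider one arc $a$, and write $d\Psi(a)=w^d\psi$, where the components of $\psi\in R^3$ have no common zero. Then $d\Psi(a)\colon R^3\to R$ has cokernel of dimension $d$, and its kernel consists of the sections of a rank two subbundle $\mathcal K$ of $\cO_\Delta^3$. The resolution is crepant, so a generator of $\wedge^2\tilde a^*T_{\tS_0}$ maps to a unit times $d\Psi(a)$ in $\wedge^2\C^3\simeq(\C^3)^*$. Thus $\tilde a^*T_{\tS_0}$ has colength $d$ in $\mathcal K$. The differential of $\pi$ is an isomorphism on $T_aP$. Summing over the arcs, the index is $\sum(d-d)=0$.

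By Lyapunov--Schmidt reduction, \eqref{eq:system} is locally a system of $n$ holomorphic equations in $n$ unknowns. This remains true if $\pi$ depends on finitely many further parameters. By Lemma~\ref{lem:wedge}, every holomorphic curve of solutions with $t=0$ that passes through $a$ lies in $P$. Hence all solutions with $t=0$ near $a$ lie in $P$, where $\pi$ is injective. So there is exactly one such solution for each value of the further parameters. It follows that the space of solutions is finite and flat over the space of all parameters. The class $v$ is locally constant over the regular $t$, which form a connected set. So the generating function is independent of $t$ and of the further parameters.

Given two slices, we may compose them with local isomorphisms so that both restrict to the same chart on $P$. Then their convex combinations are slices. So the generating function does not depend on the slice. Taking a product slice independent of $t$, we see that it is a product of factors, one for each arc.

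Finally, let an arc $a$ vary in a holomorphic family of transverse arcs $a^\sigma$. Using the slices $\pi-\pi(a^\sigma,0)$, we see that its factor is locally constant in $\sigma$. Any two transverse arcs of type $i$ are joined by a chain of such families: shrink the arcs by $w\mapsto\lambda w$, interpolate in coordinate charts, and use that $E_i\setminus\bigcup_{j\neq i}E_j$ is connected.
\end{proof}

\section{The factorization formula}\label{sec:factor}

We now pass from arcs to rational curves, and prove Theorem~\ref{thm:factor}(2).

Let $(Z_t)_{t\in T}$ be a family of smooth projective surfaces over a germ of manifold, and let $E\subset Z_0$ be an ADE configuration of $(-2)$-curves. Near $E$ the family is induced from the simultaneous resolutions, so it contracts to a family $\overline Z_t$. Assume that $\overline Z_t$ is smooth for general $t$.

Let $f\colon\PP^1\to Z_0$ meet $E$ transversally at smooth points of $E$. At finitely many points $x\in\PP^1\setminus f^{-1}(E)$, impose on maps $g\colon\PP^1\to Z_t$ a condition satisfied by $f$, of one of two kinds. Either $g(x)$ is a given point, or $g$ meets a given smooth germ of curve at $x$ to at least a given order. The points and the germs vary holomorphically with $t$. Let $\cN_g\subset g^*T_{Z_t}$ be the sheaf of infinitesimal deformations preserving these conditions. We call $g$ \emph{rigid} if $H^0(\cN_g)=H^1(\cN_g)=0$.

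We say that a solution $g$ is \emph{near $f$} if it is uniformly close to $f$ after contraction. In a fixed class, as $t\to0$, these are the solutions whose limits as stable maps consist of $f$ and of trees mapping into $E$.

\begin{prop}\label{prop:global}
Assume that $f$ is rigid. For general small $t$, there are finitely many solutions $g$ near $f$, and
\[\sum_g \operatorname{mult}(g)\,z^{[g]}=z^{[f]}\prod_i\Theta_i^{\,[f]\cdot E_i}.\]
Rigid solutions have multiplicity one. Each class $[g]-[f]$ is effective in $Q$, and the class $[f]$ occurs exactly once.
\end{prop}
\begin{proof}
If $f$ avoids $E$, this is the implicit function theorem. Otherwise choose small disjoint disks $\Delta_l$ around the points of $f^{-1}(E)$, avoiding the points with conditions. The restrictions of $f$ give transverse arcs $a_l$. Let $O\subset\PP^1$ be the complement of the open disks of half the radius, and let $A_l=O\cap\Delta_l$. All maps and sections below are continuous up to the boundary and holomorphic in the interior.

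The maps $O\to Z_t$ near $f|_O$ that satisfy the conditions form a Banach manifold $\mathcal P$, submersive over $T$. So do the maps $\coprod A_l\to Z_t$ near $f$, and we call this manifold $\mathcal L$. Since $f$ is rigid, the \v Cech map
\[\Gamma(O,\cN_f)\oplus\bigoplus_l\Gamma(\Delta_l,f^*T_{Z_0})\longrightarrow\bigoplus_l\Gamma(A_l,f^*T_{Z_0})\]
is an isomorphism. So restriction embeds $\mathcal P$ in $\mathcal L$, and its fiber at $t=0$ is transverse and complementary to $P$. Therefore $\mathcal P$ is the zero set of a submersion $\pi'$ on $\mathcal L$ that restricts to a local isomorphism on $P$.

The annuli avoid the singular points, so $\mathcal L$ is a split submanifold of the space of pairs consisting of $t$ and a map $\coprod A_l\to\C^3$. Extend $\pi'$ to that space, and compose it with restriction from the disks to the annuli. This gives a slice $\pi$. For regular $t$, the solutions of \eqref{eq:system} are exactly the solutions $g$ near $f$, and $[g]=[f]+v$. The tangent space to the system at $g$ is $H^0(\cN_g)$. So the first two assertions follow from Proposition~\ref{prop:local}.

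The class $[g]-[f]$ is that of the trees in a limiting stable map, so it is effective. If it is zero, the limit is $f$ itself, which deforms uniquely because it is rigid.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:factor}(2)]
By (Y2) we may work on $Y_0$. Choose $p$ as in (Y1) and Lemma~\ref{lem:general}. The stack in (Y1) is a finite disjoint union of the closed subsets $M_f(v)$ of decorated cores with core $f\in\mathcal C(L,p)$ and with trees of total class $v$. So each $M_f(v)$ is an open and closed substack. It suffices to show that its virtual degree is the coefficient of $z^v$ in $\prod_i\Theta_i^{[f]\cdot E_i}$.

This statement is algebraic and does not involve the spine. By the Lefschetz principle we may assume that $p$ and $f$ are defined over $\C$. Let $T$ parametrize the deformations of $(Y_0',D')$ together with the point $p$. By deformation invariance of the virtual class, the virtual degree of $M_f(v)$ is the virtual number of nearby stable maps over a very general $t$. The interior then has no complete curves, so these maps are cores. They pass through a general point, so their logarithmic tangent bundles are trivial, as in Lemma~\ref{lem:general}. For these cores and for $f$ we have $\cN\simeq\cO(-1)^{\oplus2}$, so all of them are rigid. Now apply Proposition~\ref{prop:global}.
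\end{proof}

\section{Sheaves and Hecke correspondences}\label{sec:hecke}

In this section and the next, we fix a connected Dynkin diagram and a vertex $i$, and construct $W_i$. We begin with a surface on which $\Theta_i$ appears alone. A rational curve is called \emph{immersed} if its normalization map is an immersion.

\begin{lem}\label{lem:model}
There are a family of Looijenga pairs $(Z_t,D)$ over a germ $T$, a configuration $E\subset Z_0\setminus D$ of the given type, and an immersed rational curve $C\subset Z_0$, not contained in $D$, with $C\cdot D=1$ and $C\cdot E_j=\delta_{ij}$, such that for very general $t$:
\begin{enumerate}
\item $Z_t\setminus D$ contains no complete curve;
\item every irreducible rational curve of class $[C]+v$, with $v\in Q$, that is not contained in $D$ is immersed.
\end{enumerate}
\end{lem}
\begin{proof}
We first find a pair $(Z^-,D)$ containing $E$, and an irreducible rational curve $C^-$ with $C^-\cdot E_j=\delta_{ij}$ and $k=C^-\cdot D\ge2$. Since we may pass to a subconfiguration, it suffices to treat the types $D_n$ and $E_8$.

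For $D_n$, take $\PP^2$ with the boundary $\{x=y^2\}\cup\{x=1\}$. Blow up the common point at infinity of the lines $x=0$ and $x=1$. Then blow up the origin $n$ times along the conic. The line $x=0$ and the first $n-1$ exceptional curves over the origin form a $D_n$ configuration. For the line, take $C^-$ to be a general line. For the first exceptional curve, take a general line through the origin. For the $j$-th, with $j\ge2$, take the curve $(x,y)=(w^2,w+w^{j-1})$. It has contact of order $j$ with the conic, and $k=2\max(2,j-1)+2-j\ge3$.

For $E_8$, take a nodal Weierstrass cubic $\{G(x,y)=0\}$, and blow up its flex at infinity eight times along the cubic. The line at infinity and the first seven exceptional curves form an $E_8$ configuration. For the line and the first two exceptional curves, take respectively a general line, a general line through the flex, and a smooth conic tangent to the cubic at the flex. For the $j$-th exceptional curve, with $3\le j\le 7$, let $\mathbf m$ be the monomial among $x^3,xy,x^2,y,x$ that has a pole of order $9-j$ at the flex. Take the Weierstrass cubic $G+\epsilon\,\mathbf m=c$, where $\epsilon\ne0$ is small and $c$ is a critical value of the left-hand side. It is irreducible and singular, it has contact of order $j$ at the flex, and $k=9-j\ge2$.

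The rational curve $C^-$ moves in a family of dimension at least $k-1$. The normal sheaf $N$ of its normalization has degree $k-2$. At a general point of any family of distinct rational curves, the tangent space injects into $H^0(N/\mathrm{torsion})$ \cite{AC}. Hence
\begin{equation}\label{eq:AC}
\parbox{0.85\textwidth}{non-immersed rational curves of anticanonical degree $k\ge2$ move in families of dimension at most $k-2$.}
\end{equation}
Replace $C^-$ by a general deformation. It is immersed, with $N\simeq\cO(k-2)$. So it is free, and it meets $D$ transversally at smooth points $p_1,\dots,p_k$. No nonzero section of $N$ vanishes at all of them, so these tuples move in a family of dimension $k-1$. They therefore fill an open subset of the hypersurface $\cO_D(\sum p_a)\simeq\cO(C^-)|_D$. In particular the $p_a$ are distinct.

Let $Z_0$ be the blowup at $p_1,\dots,p_{k-1}$, and let $C$ be the strict transform of $C^-$. Let $T$ parametrize the deformations of $(Z^-,D)$ together with these $k-1$ points of $D$. This family is versal for $(Z_0,D)$, which gives (1). Statement (2) follows from \eqref{eq:AC}, because a family of dimension at most $k-2$ does not pass through $k-1$ general points of $D$.
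\end{proof}

The normalization $f$ of $C$ has normal bundle $\cO(-1)$. Fix its parametrization by requiring three points of $\PP^1$ to map to three germs of curves transverse to $C$. Then $\cN_f$ is an extension of $\cO(-1)$ by $\cO(-1)$, so $f$ is rigid. The same holds for the nearby immersed curves. Put $\beta_v=[C]+v$. Proposition~\ref{prop:global} now gives the following.

\begin{cor}\label{cor:model}
The polynomial $\Theta_i$ lies in $\Z_{\ge0}[z^{E_1},\dots,z^{E_r}]$ and has constant term $1$. For very general small $t$, its coefficient of $z^v$ is the number of rational curves on $Z_t$ whose cycle is close to $C+v$.
\end{cor}

Call a pure one-dimensional sheaf $F$ with $\chi(F)=1$ \emph{stable} if every proper subsheaf has $\chi\le0$. Equivalently, every nonzero quotient has $\chi\ge1$. This agrees with Gieseker stability and semistability for any polarization. Let $M_v\to T$ be the moduli space of stable sheaves of class $\beta_v$ whose support contains no component of $D$, and let $M_{v,t}$ be its fibers. It is a fine moduli space, and it is proper over the space of such supports. On $Z_0$, put $\cE_j=\cO_{E_j}(-1)$.

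\begin{lem}\label{lem:sheaves}
Let $F\in M_{v,t}$ and $F'\in M_{v',t}$.
\begin{enumerate}
\item Every nonzero map $F'\to F$ is surjective, and $\Ext^2(F,F')=0$. Hence $M_v$ is smooth over $T$, of even relative dimension $d_v=\beta_v^2+1$.
\item Let $t=0$. Then $\Hom(F,\cE_j)=\Ext^2(\cE_j,F)=0$, and
\[\dim\Ext^1(\cE_j,F)-\dim\Hom(\cE_j,F)=\beta_v\cdot E_j.\]
Every nonzero map $\cE_j\to F$ is injective with stable cokernel. Every nonsplit extension of $F$ by $\cE_j$ is stable.
\item On a dense open subset of $M_{v,0}$, at least one of $\Hom(\cE_j,F)$ and $\Ext^1(\cE_j,F)$ vanishes.
\end{enumerate}
\end{lem}
\begin{proof}
(1) The image of a nonzero map has $\chi\ge1$, so it is all of $F$. Since $F\otimes K=F(-D)$ is a proper subsheaf of $F$, we get $\Hom(F',F\otimes K)=0$. Now apply Serre duality. The dimension follows from Riemann--Roch, and it is even because $\beta_v\cdot K=-1$.

(2) All subsheaves of $\cE_j$ have $\chi\le0$, which gives the first vanishing. The second follows by duality, as $K$ is trivial on $E_j$. The formula is Riemann--Roch. A nonzero map $\cE_j\to F$ is injective because $F$ is pure. Quotients of its cokernel are quotients of $F$, so the cokernel is stable. Finally, a subsheaf with $\chi\ge1$ of an extension of $F$ by $\cE_j$ surjects onto $F$, and meets $\cE_j$ in a subsheaf with $\chi=0$. That subsheaf is $0$ or $\cE_j$, and in the first case the extension splits.

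(3) Work on the open set where $\dim\Hom(\cE_j,F)$ is locally constant, and let $\iota\colon\cE_j\to F$ be nonzero. Then $\iota$ extends along every first-order deformation of $F$. So $\iota^*\colon\Ext^1(F,F)\to\Ext^1(\cE_j,F)$ is zero. Its cokernel injects into $\Ext^2(F/\cE_j,F)$, which vanishes by (1).
\end{proof}

\begin{construction}
Let $H_j\to M_{v,0}\times M_{v+E_j,0}$ be the derived moduli space of exact sequences
\[0\to\cE_j\to F'\to F\to0\]
with $F$ and $F'$ stable, up to scaling $\cE_j$. By Lemma~\ref{lem:sheaves}(2), it is the projectivization of $\RHom(\cE_j,F')$ over the second factor, and of $\RHom(F,\cE_j)[1]$ over the first. Both complexes have amplitude $[0,1]$. So $H_j$ is proper over each factor, and it has a virtual class of dimension $(d_v+d_{v+E_j})/2$.

We view this class as a correspondence in Borel--Moore homology, supported on the pairs of sheaves whose support cycles differ by an element of $Q$. We denote it by $\tilde f_j$ when it goes from $v$ to $v+E_j$, and by $\tilde e_j$ in the other direction. Correspondences are composed by convolution \cite[\S2.7]{CG}.
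\end{construction}

\begin{prop}\label{prop:relations}
We have $\tilde e_j\tilde f_l=\tilde f_l\tilde e_j$ for $j\ne l$. On $M_{v,0}$, with $n=\beta_v\cdot E_j$, the difference $\tilde e_j\tilde f_j-\tilde f_j\tilde e_j$ is $(-1)^{n-1}n$ times the diagonal.
\end{prop}
\begin{proof}
The moduli spaces are smooth, so each composition is the pushforward of the virtual class of a derived fiber product. For $\tilde e_j\tilde f_l$, this fiber product parametrizes a stable sheaf $F'$ with nonzero maps $\cE_j\to F'$ and $\cE_l\to F'$, up to scalars. For $\tilde f_l\tilde e_j$, it parametrizes a stable sheaf $F''$ with nonzero classes in $\Ext^1(F'',\cE_j)$ and $\Ext^1(F'',\cE_l)$, up to scalars.

If $j=l$, remove the loci where the two maps, or the two classes, are proportional. These loci map to the diagonal. By Lemma~\ref{lem:sheaves}(2), applied twice, both remaining spaces are the derived moduli space of exact sequences
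\[0\to\cE_j\oplus\cE_l\to F'\to F''\to0\]
with $F'$ and $F''$ stable. This proves the first assertion. For $j=l$, it shows that the difference is supported on the diagonal. By dimension, it is a multiple of the diagonal on each component of $M_{v,0}$.

We compute this multiple on the open set $M^\circ$ of Lemma~\ref{lem:sheaves}(3). If $n=0$, both compositions are empty over $M^\circ$. Let $n>0$. Then $\Hom(\cE_j,F)=0$ on $M^\circ$, so $\tilde f_j\tilde e_j$ does not contribute, and $H_j$ is a $\PP^{n-1}$-bundle $H^\circ\to M^\circ$. For each extension $F'$ in $H^\circ$, the space $\Hom(\cE_j,F')$ is one-dimensional. So $H^\circ\to M_{v+E_j,0}$ is an injective immersion. By the self-intersection formula, the multiple is the top Chern number of its normal bundle, of rank $n-1$, on a fiber $\PP^{n-1}$.

On that fiber, $[F']=[F]+[\cE_j\boxtimes\cO(1)]$ in $K$-theory. Up to trivial bundles, the tangent bundle $\Ext^1(F',F')$ is therefore $n\,\cO(1)+n\,\cO(-1)$, and the tangent bundle of $H^\circ$ is $n\,\cO(1)$. So the normal bundle is $n\,\cO(-1)$ up to trivial bundles, and its top Chern number is $(-1)^{n-1}n$.

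The case $n<0$ is symmetric. Now $\Ext^1(F,\cE_j)=0$ on $M^\circ$, the quotients $F''=F/\cE_j$ form a $\PP^{-n-1}$-bundle, and each $\Ext^1(F'',\cE_j)$ is one-dimensional. Only $\tilde f_j\tilde e_j$ contributes, and its multiple is $(-1)^{n-1}(-n)$.
\end{proof}

We now correct the signs. Write $v=\sum v_lE_l$, and write $l\sim j$ for adjacent vertices. Put
\[\sigma_j(v)=(-1)^{\sum_{l\sim j,\,l<j}v_l},\qquad \tau_j(v)=-(-1)^{\delta_{ij}+\sum_{l\sim j,\,l>j}v_l}.\]
On $M_{v,0}$, set $f_j=\sigma_j(v)\tilde f_j$, $e_j=\tau_j(v)\tilde e_j$ and $h_j=\beta_v\cdot E_j$. Neither sign depends on $v_j$, and their product is $(-1)^{h_j-1}$. Moreover, $\tau_j$ depends on $v_l$ exactly when $\sigma_l$ depends on $v_j$. Hence
\begin{equation}\label{eq:chevalley}
[e_j,f_l]=\delta_{jl}h_j,\qquad [h_j,e_l]=a_{jl}e_l,\qquad [h_j,f_l]=-a_{jl}f_l,
\end{equation}
where $a_{jl}=-E_j\cdot E_l$ is the Cartan matrix.

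\section{Vanishing cycles}\label{sec:vanishing}

In this section, we find a space on which the correspondences act and whose graded dimension is $\Theta_i$. This will prove Theorem~\ref{thm:factor}(1).

\begin{construction}
Let $\Lambda_v\subset M_{v,0}$ be the compact set of sheaves with support cycle $C+v$. It is empty unless $v$ is effective and $d_v\ge0$. Since $Q$ is negative definite, only finitely many $v$ occur.

Choose $m>C\cdot\beta_v$ for all these $v$. At $m$ general points of $C$, choose small disks $B_1,\dots,B_m$ transverse to $C$, with coordinates $u_a$ centered on $C$, and extend them to the family $Z_t$. A cycle close to $C+v$ meets each $B_a$ in one point. The coordinates of these points define a holomorphic map $u=(u_1,\dots,u_m)$ from a neighborhood of $\Lambda_v$ in $M_v$ to $\C^m$. We take this neighborhood to be a union of fibers of the support map.

A divisor of class $\beta_v$ on $Z_0$ through the $m$ centers contains $C$, and so equals $C+v$. Thus $(u,t)^{-1}(0,0)=\Lambda_v$, and after shrinking, $(u,t)$ is proper over a neighborhood of the origin. For $c\in\C^m$, put $\varphi=\sum c_au_a$. By a \emph{critical point} we mean a critical point of $\varphi$ on a fiber $M_{v,t}$.
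\end{construction}

Let $\Omega_t$ be a holomorphic family of nowhere vanishing two-forms on $Z_t\setminus D$ with simple poles along $D$. Let $\Gamma\not\subset D$ be an integral curve of class $\beta_v$, and let $q=\Gamma\cap D$. Contraction with $\Omega_t$ identifies $\cO_\Gamma(\Gamma)$ with $\omega_\Gamma(q)$. By the residue theorem, it identifies $H^0(\cO_\Gamma(\Gamma))$ with $H^0(\omega_\Gamma)$. The next lemma is well known (compare \cite{FGS}).

\begin{lem}\label{lem:tangent}
Let $F\in M_{v,t}$ have integral support $\Gamma$, and let $\Gamma'=\Spec\sEnd(F)$, a partial normalization of $\Gamma$. The image of the differential of the support map at $F$ is $H^0(\omega_{\Gamma'})\subset H^0(\omega_\Gamma)$.
\end{lem}
\begin{proof}
Locally $F$ is the cokernel of a square matrix $A$, and $\Gamma=\{\det A=0\}$. So the image of $\mathcal Ext^1(F,F)\to\cO_\Gamma(\Gamma)$ is $I\cdot\cO_\Gamma(\Gamma)$, where $I$ is generated by the entries of the adjugate of $A$. The rows of the adjugate generate $F^\vee=\mathcal Hom(F,\cO_\Gamma)$, so $I$ is the image of $F\otimes F^\vee\to\cO_\Gamma$. Hence $I^\vee=\sEnd(F)$. Torsion-free sheaves on the Gorenstein curve $\Gamma$ are reflexive, so $I\otimes\omega_\Gamma$ is the pushforward of $\omega_{\Gamma'}$.

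The kernel of $\mathcal Ext^1(F,F)\to\cO_\Gamma(\Gamma)$ has finite support, and $\Ext^1(F,F)$ surjects onto $H^0(\mathcal Ext^1(F,F))$. So the image is $H^0(\omega_{\Gamma'}(q))=H^0(\omega_{\Gamma'})$.
\end{proof}

In particular, if $\nu\colon\PP^1\to\Gamma$ is the normalization of a rational curve, then $\nu_*\cO_{\PP^1}$ is a critical point for every $c$. The next proposition gives the converse.

\begin{prop}\label{prop:critical}
For almost every $c$, there is a neighborhood of $\Lambda_v$ in $M_v$ in which:
\begin{enumerate}
\item every critical point with $t=0$ lies in $\Lambda_v$;
\item every critical point with integral support is of the form $\nu_*\cO_{\PP^1}$.
\end{enumerate}
\end{prop}
\begin{proof}
(1) Stratify the analytic set $\{(F,c)\mid t=0,\ \sum c_a\,du_a=0\text{ at }F\}$ by manifolds. On each stratum, $\sum c_a\,du_a=0$, and therefore $\sum dc_a\wedge du_a=0$. Take for $c$ a regular value of the projections of all strata to $\C^m$. Contracting with a tangent vector $\zeta$ to the fiber over $c$ gives $\sum du_a(\zeta)\,dc_a=0$, so $du(\zeta)=0$. Thus $u$ is locally constant on the critical locus. The components that meet $\Lambda_v$ lie in it, and the others stay away from it.

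(2) On forms $\eta\in H^0(\omega_\Gamma)$, the differential of $\varphi$ is
\[\xi(\eta)=\sum_a c_a\,\frac{\eta}{\iota_{\partial/\partial u_a}\Omega_t}\bigg|_{\Gamma\cap B_a}.\]
Let $\overline C$ be the image of $C$ in the contracted surface $\overline Z_0$. Choose a coordinate $w$ on its normalization so that the preimage $\Sigma$ of the singular points of $\overline C$ does not contain $\infty$. Consider the finitely many forms
\[\eta_{x,y}=\frac{dw}{(w-x)(w-y)},\qquad x,y\in\Sigma,\]
where $x=y$ is allowed. They have no zeros. So for general $c$, we have $\xi(\eta_{x,y})\ne0$ for all $x,y$. We show that (2) holds for such $c$.

If $\Gamma'$ has arithmetic genus zero, then $\Gamma'=\PP^1$, and $F=\nu_*\cO_{\PP^1}$ because $\chi(F)=1$. By Lemma~\ref{lem:tangent}, the other critical points with integral support form a Zariski open subset of the critical locus. If (2) fails, the curve selection lemma gives a family $F_s$ over a disk, with $F_0\in\Lambda_v$, such that for $s\neq0$ the sheaf $F_s$ is critical, has integral support, and satisfies $p_a(\Gamma'_s)>0$.

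Push this family forward to the contracted surfaces, and divide by torsion. We obtain a rank one sheaf on an integral surface, proper over the disk. The special fiber of that surface is supported on $\overline C$ and is generically reduced. Let $\mathcal G$ be the spectrum of the $S_2$-hull of the endomorphism algebra of this sheaf. Then $\mathcal G$ is a Cohen--Macaulay surface, flat and proper over the disk, with fiber $\Gamma'_s$ for small $s\ne0$. Its special fiber $\mathcal G_0$ is Cohen--Macaulay and generically reduced. So it is a partial normalization of $\overline C$, and $p_a(\mathcal G_0)>0$.

Thus $\mathcal G_0$ is a singular rational curve. Its normalization either identifies two points $x\ne y$ of $\Sigma$, or fails to be an immersion at a point $x=y$ of $\Sigma$. In both cases $\eta_{x,y}\in H^0(\omega_{\mathcal G_0})$. Since $h^0(\omega_{\mathcal G_s})$ is constant, this form extends to a family $\eta_s\in H^0(\omega_{\Gamma'_s})$. By Lemma~\ref{lem:tangent}, $\xi(\eta_s)=0$ for $s\neq0$. Letting $s\to0$ gives $\xi(\eta_{x,y})=0$, a contradiction.
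\end{proof}

Fix $c$ satisfying Proposition~\ref{prop:critical} for all $v$. For $0<\rho\ll\epsilon\ll1$, independent of $v$, put
\[U_{v,t}=\{F\in M_{v,t}\mid \|u\|\le\epsilon,\ |\varphi|\le\rho\},\qquad U'_{v,t}=U_{v,t}\cap\{\varphi=\rho\}.\]

\begin{prop}\label{prop:thimbles}
The homology $H_*(U_{v,0},U'_{v,0};\C)$ is concentrated in degree $d_v$. Its dimension is the coefficient of $z^v$ in $\Theta_i$.
\end{prop}
\begin{proof}
By Proposition~\ref{prop:critical}(1), $\varphi$ is a submersion on $M_{v,0}\setminus\Lambda_v$ near $\Lambda_v$. By the curve selection lemma, $\{\|u\|=\epsilon\}$ is transverse to $\{\varphi=0\}$ for all small $\epsilon$. It is then transverse to all fibers of $\varphi$ over $|\varphi|\le\rho$, for small $\rho$ and $t$. For $t$ small compared with $\rho$, there are no critical points on $|\varphi|=\rho$. Since $M_v\to T$ is smooth, Ehresmann's theorem shows that the pairs $(U_{v,t},U'_{v,t})$ are homeomorphic for all such $t$.

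Take $t$ very general. A curve of class $\beta_v$ containing no component of $D$ has exactly one component that meets $D$, and that component has multiplicity one. By Lemma~\ref{lem:model}(1), the curve is integral. By Proposition~\ref{prop:critical}(2), the critical points in $U_{v,t}$ correspond to the rational curves among the supports. As $t\to0$, the critical points tend to $\Lambda_v$. So these curves are exactly the finitely many curves of Corollary~\ref{cor:model}. The critical points being isolated, $U_{v,t}$ is obtained from $U'_{v,t}$, up to homotopy, by attaching cells of dimension $d_v$.

Since $d_v$ is even, the number of cells is $\chi(U_{v,t})-\chi(U'_{v,t})$. The fibers of the support map are compactified Jacobians of integral curves. By Beauville \cite[\S\S2--3]{Be}, such a fiber has Euler characteristic $0$ if the curve has positive geometric genus, and $1$ if the curve is rational and immersed. Our rational curves are immersed by Lemma~\ref{lem:model}(2), and none of them occurs in $U'_{v,t}$. So the number of cells is the number of rational curves.
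\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:factor}(1)]
Put
\[W_i=\bigoplus_v H_*(U_{v,0},U'_{v,0};\C).\]
The pair $(U_{v,0},U'_{v,0})$ has the same homology as the preimage under $u$ of the pair of open sets
\[\{\|u\|<\epsilon,\ |\varphi|<\rho\}\ \supset\ \{\|u\|<\epsilon,\ |\varphi|<\rho,\ \operatorname{Re}\varphi>\rho/2\}.\]
These open subsets of $\C^m$ do not depend on $v$. The correspondences $H_j$ are proper over both factors, and they change the support cycle only by $E_j$. So they preserve the union of the $\Lambda_v$ and commute with $u$. For small $\epsilon$, they therefore act on $W_i$ by convolution, and the relations \eqref{eq:chevalley} hold.

The Serre relations follow because $W_i$ is finite-dimensional. Indeed, for $l\neq j$, the element $e_l\in\operatorname{End}(W_i)$ is killed by $\operatorname{ad}f_j$ and has weight $a_{jl}$, so $(\operatorname{ad}e_j)^{1-a_{jl}}e_l=0$. The same argument applies to $f_l$. Hence $\fg$ acts on $W_i$. On the summand indexed by $v$, the element $h_j$ acts by $\delta_{ij}+v\cdot E_j$, so this summand has weight $\varpi_i-\sum v_l\alpha_l$. Proposition~\ref{prop:thimbles} gives the character.
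\end{proof}

\section{Positivity and the gluing formula}\label{sec:end}

We can now prove the remaining statements.

\begin{proof}[Proof of Theorem~\ref{thm:factor}(3)]
The substitution
\[\mu\colon z^\gamma\longmapsto z^\gamma\prod_i\Theta_i^{\,\gamma\cdot E_i}\]
is a ring homomorphism from the monoid ring of the dominant classes to $\Z[H_2(Y,\Z)]$. By Corollary~\ref{cor:model}, $\mu(z^\gamma)$ is $z^\gamma$ plus terms of higher degree for an ample class on $Y_0$. So $\mu$ is injective. By Theorem~\ref{thm:factor}(2), it sends $\sum_\gamma n(L,\gamma)z^\gamma$ to $N(L)$. This shows that $n(L,\gamma)$ does not depend on $p$, and the gluing formula for these numbers follows from (Y3).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Put
\[V(L)=\bigoplus_\gamma\Big(\bigotimes_{i=1}^r W_i^{\otimes\,\gamma\cdot E_i}\Big)^{\oplus n(L,\gamma)}.\]
In the summand indexed by $\gamma$, place the vectors of weight $\sum_i(\gamma\cdot E_i)\varpi_i-\sum_l v_l\alpha_l$ in degree $\gamma+v$. This is a graded $\fg$-module, and its graded dimension is $N(L)$ by Theorem~\ref{thm:factor}.

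A graded $\fg$-module splits according to the cosets of $Q$, and within one coset the weight determines the degree. So it is determined up to isomorphism by its graded dimension. This gives uniqueness. Together with (Y3), it gives $V(L^3)\simeq V(L^1)\otimes V(L^2)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:ineq}]
By the Weyl character formula, the coefficient in (1) is the multiplicity in $V(L)$ of the irreducible module whose highest weight vector has degree $\beta$. Each of the $n(L,\beta)$ summands indexed by $\beta$ contains that module. Statement (2) holds because the multiplicities of dominant weights of a finite-dimensional module weakly increase as one descends in the dominance order.
\end{proof}

\end{document}
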